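\documentclass[11pt]{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}
\usepackage[shortlabels]{enumitem}

\newcommand{\op}[1]{\textsf{#1}}

\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}

\begin{document}

\title{Atomic Embeddability in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Atomic embeddability contains clustered planarity and the thickenability of 2-polyhedra as special cases. Fulek and T\'oth showed that it can be tested in $O(n^8)$ time. Bl\"asius, Fink, and Rutter lowered the bound to $O(n^2)$, and Fink and Rutter to $O(n\Delta)$, where $\Delta$ is the largest number of edges in a pipe. The last bound is still quadratic in the worst case.

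We give a deterministic algorithm that tests atomic embeddability in $O(n)$ time, which is optimal. The same bound follows for synchronized planarity, thickenability, flat clustered planarity, and the simultaneous embeddability of two graphs with a connected intersection. For an arbitrary hierarchy of clusters the running time is $O(n+d)$, where $d$ is the number of crossings between edges and cluster boundaries.
\end{abstract}

\section{Introduction}
\label{sec:intro}

\paragraph{Clustered planarity} (\textbf{c-planarity}) asks for a crossing-free drawing of a graph that respects a laminar family of vertex sets, called clusters. Each cluster must be enclosed by a simple closed curve, the curves must be pairwise disjoint, and no edge may cross a curve twice. The question goes back to Lengauer~\cite{Len89} and to Feng, Cohen, and Eades~\cite{FCE95}, who handled connected clusters. The general case stayed open until the work of Fulek and T\'oth~\cite{FT22}.

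\paragraph{Thickenability.}
A 2-dimensional polyhedron is \textbf{thickenable} if some orientable 3-manifold contains a copy of it. Neuwirth~\cite{Neu68} expressed this property through embeddings of the vertex links in the sphere. The first efficient approach to his condition is due to Carmesin~\cite{Car17}, and the algorithm in~\cite{FT22} builds on it.

\paragraph{Atomic embeddability} covers both problems; see~\cite{AFT19,FT22}. Let $G$ and $H$ be loopless multigraphs, and call the vertices of $H$ \textbf{atoms} and its edges \textbf{pipes}. Let $\varphi:G\to H$ be simplicial: it sends vertices to atoms and edges to atoms or pipes, and it respects incidences. Take an oriented sphere for each atom. For each pipe, remove a disc from the spheres of its two atoms and glue the two boundary circles so that the orientations agree. Denote the resulting surface by $\mathcal H$.

\begin{problem}[\textsc{Atomic embeddability}]
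Given $\varphi:G\to H$, decide whether $G$ has an embedding in $\mathcal H$ with the following properties. Every vertex or edge that is mapped to an atom lies on the sphere of that atom. Every edge that is mapped to a pipe crosses the circle of that pipe exactly once and meets no other circle.
\end{problem}

The \textbf{size} $n$ of an instance is the total number of vertices and edges of $G$ and $H$. The algorithm of Fulek and T\'oth takes $O(n^8)$ time. Bl\"asius, Fink, and Rutter~\cite{BFR23} recast the problem as \textsc{synchronized planarity} and solved it in $O(n^2)$ time. Fink and Rutter~\cite{FR23} sped up that algorithm with a dynamic SPQR-tree and obtained $O(n\Delta)$, where $\Delta$ is the maximum number of edges in a pipe. To our knowledge this is the best previous bound.

\paragraph{Results.}
We prove that \textsc{atomic embeddability} and \textsc{synchronized planarity} can be decided deterministically in $O(n)$ time (Theorem~\ref{thm:main}). We work on a RAM with words of $O(\log n)$ bits. The only nontrivial subroutines are the static linear-time algorithms for planarity and triconnected components. For c-planarity, the bound $O(n+d\Delta)$ of~\cite{FR23} improves to $O(n+d)$, where $d$ counts the crossings between edges and cluster boundaries. Further consequences are listed in Section~\ref{sec:appl}. Like the main theorem of~\cite{FT22}, our theorem concerns the decision problem.

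\paragraph{Earlier techniques.}
The use of Belyi's theorem, the test for toroidal instances, and the doubling trick in our preprocessing are taken from~\cite{FT22}. Our elementary operation combines two operations of~\cite{BFR23}, the propagation of embedding trees and the joining of cut vertices. Its repeated application resembles the expansion graph of Bl\"asius and Rutter~\cite{BR16a}, and our data structure is a compressed form of their cd-tree~\cite{BR16b}. The main loop is modeled on Je\.z's recompression of strings~\cite{Jez15}, in which a greedy cut removes a constant fraction of the input and repetitions are handled separately. Our treatment of repetitions is reminiscent of Rauzy induction~\cite{Rau79}. The recursion in Section~\ref{ssec:collide} has the shape of the space-time decompositions used for stencil computations~\cite{FS05}. The main new ingredient is a way to simulate many operations at once in time proportional to the potential that they release (Lemmas~\ref{lem:thin}--\ref{lem:colltime}).

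\paragraph{Organization.}
Section~\ref{sec:atomic} describes and analyzes the algorithm. Section~\ref{sec:appl} applies it to other problems and states what remains open.

\section{Atomic Embeddings}
\label{sec:atomic}

We first restate the problem in terms of rotations. After an overview (Section~\ref{ssec:overview}), we introduce the objects, operations, and data structures of the algorithm in Sections~\ref{ssec:prelim}--\ref{ssec:toroidal}. Section~\ref{ssec:main} presents the main loop and proves its correctness, and Section~\ref{ssec:time} bounds the running time.

\paragraph{Local graphs.}
All graphs are finite loopless multigraphs. A \textbf{rotation} of a vertex is a cyclic order of its edges. A rotation system is \textbf{planar} if every component has an embedding in the oriented sphere with these rotations. The \textbf{local graph} of an atom $\nu$ consists of the subgraph of $G$ mapped to $\nu$ and one virtual vertex for each pipe at $\nu$. Every edge that leaves $\nu$ through a pipe is redirected to end at the virtual vertex of that pipe.

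\begin{observation}[{\cite[Section~2]{FT22}}]\label{obs:local}
An instance of \textsc{atomic embeddability} is positive if and only if the local graphs have planar rotation systems in which the two virtual vertices of each pipe have opposite rotations.
\end{observation}

From now on, a \textbf{pipe} is a pair of distinct vertices of equal degree together with a bijection between their edges. We say that the two vertices are \textbf{matched}. The pipe is \textbf{satisfied} if the bijection maps the rotation of one vertex to the reverse of the rotation of the other. Observation~\ref{obs:local} is a linear-time reduction to the following problem from~\cite{BFR23}.

\begin{problem}[\textsc{Synchronized planarity}]
The input is a graph, a set of vertex-disjoint pipes, and disjoint groups of unmatched vertices, where each vertex in a group has a reference rotation. Decide whether some planar rotation system satisfies all pipes and, within each group, either agrees with all reference rotations or reverses them all.
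\end{problem}

\subsection{High Level Overview}
\label{ssec:overview}

We transform the instance so that every component is a \emph{cone}, that is, a forest together with one further vertex, the apex. If the apices of two cones are matched, we can join the cones and break the result into new cones. This operation is called a \emph{move}. A move lowers a potential, initially $O(n)$, by an amount proportional to the number of \emph{vertices} involved. Its cost, however, is proportional to the number of \emph{edges}. By planarity, the difference is due to parallel edges, and the task is to avoid handling these again and again.

To this end we organize the cones into rooted trees, called \emph{hierarchies}. An edge that runs through many cones of a hierarchy is stored only once. Two hierarchies with matched apices form a \emph{peak}. We eliminate a peak by a \emph{collision}, in which the two hierarchies pass through each other by a sequence of moves. These moves are arranged in a grid, which we process recursively. Each recursive call keeps only four edges from every parallel class. A conservation law shows that the calls on $b\times b$ subgrids cost only a $1/b$ fraction of the released potential, up to a term linear in the size of the peak. Summing over the scales gives a geometric series.

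The main loop works in rounds. Each round shrinks the size of the stored representation by a constant factor, although the system that it represents may shrink much more slowly. A round on a representation of size $W$ costs $O(W\log (n/W)+W)$ plus the released potential, and these costs add up to $O(n)$.

\subsection{Preliminaries}
\label{ssec:prelim}

A vertex is \textbf{large} if its degree is at least 4, and \textbf{small} otherwise. The \textbf{weight} of a large vertex is $w(v)=\deg(v)-3$. Note that $1\le w(v)$ and $\deg(v)\le 4w(v)$. A pipe has the weight of either of its vertices.

\begin{definition}
A \textbf{system} consists of a graph, a set of pipes that forms a perfect matching of the large vertices, and a set of equations $\xi\oplus\eta=c$, where $\xi,\eta$ are Boolean variables and $c\in\{0,1\}$. The rotation of each vertex of degree 3 is encoded by one of the variables; there may be further variables. A \textbf{solution} is a planar rotation system, together with values of the further variables, that satisfies all pipes and equations.
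\end{definition}

A system is \textbf{positive} if it has a solution. Two systems are \textbf{equivalent} if both or neither are positive.

Let $r$ and $r'$ be matched vertices in different components. To \textbf{join} the components, delete $r$ and $r'$ and fuse each edge at $r$ with its partner at $r'$. If the pipe is satisfied, then planar rotation systems of the two components induce a planar rotation system of the join: remove small discs around $r$ and $r'$ and glue the two spheres. The converse is false in general.

\paragraph{Standard facts.} We use the following three results.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} A rotation system is planar if and only if its restriction to each block is planar and no two blocks alternate around a common vertex.
\item\label{F2} A block $B$ with at least three edges has an SPQR-tree~\cite{DT96}. Its skeletons are cycles (S), two poles joined by at least three edges (P), or simple 3-connected graphs (R). The P-skeletons with $k$ edges correspond to the vertex pairs with $k\ge3$ bridges in $B$. The planar rotation systems of $B$ correspond to independent choices of planar embeddings of the skeletons. For a vertex $v$, the skeletons that contain $v$ form a subtree. Attach each edge of $B$ at $v$ as a leaf to the skeleton that contains it, and call the resulting tree $T_{v,B}$. If each inner node of $T_{v,B}$ is given the rotation of $v$ in its skeleton, then the cyclic order of the leaves is the rotation of $v$ in $B$. Blocks, SPQR-trees, and embeddings of the skeletons can be computed in linear time~\cite{GM01,HT73,HT74}.
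\item\label{F3} For every connected bipartite graph embedded in the sphere, some simple closed curve avoids the vertices and crosses each edge exactly once. This follows from Belyi's theorem~\cite{Bel83}; see also~\cite{FT22} and~\cite[Section~2]{BFR23}.
\end{enumerate}

\begin{definition}
A \textbf{cone} is a connected graph $F$ with a distinguished large vertex $r$, the \textbf{apex}, such that $F-r$ is a forest and every vertex of degree at most 2 in $F$ is isolated in $F-r$. The vertices of $F-r$ are the \textbf{nodes} of $F$. A cone with only one node is a \textbf{dipole}.
\end{definition}

We write $w(F)=w(r)$. The \textbf{loss} of $F$ is
\[
\ell(F)=w(F)-\sum_{y\text{ large node of }F}w(y).
\]
We also put $\kappa(F)=\max\{0,t-1\}$, where $t$ is the number of trees of $F-r$ that send at least two edges to $r$.

\begin{lemma}\label{lem:loss}
A dipole has $\ell=\kappa=0$. Any other cone $F$ has at most $4\ell(F)$ nodes. In particular, $\kappa(F)\le4\ell(F)$ for every cone.
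\end{lemma}
\begin{proof}
The claim about dipoles is immediate. Let $F$ have $N\ge2$ nodes. Consider a tree of $F-r$ with $k$ nodes and $e$ edges to $r$. Its degrees in $F$ sum to $e+2(k-1)$. If they are all at least 3, then its large nodes have total weight $e-k-2$, so the tree contributes $k+2$ to $\ell(F)+3$. Otherwise $k=1$, and the tree contributes $e\ge k$. If a tree of the first kind exists, then $\ell(F)\ge N-1\ge N/2$. If not, then $\ell(F)=w(r)\ge\deg(r)/4\ge N/4$.
\end{proof}

For a system whose components are cones, we define the \textbf{potential}
\[
\Phi=\sum_F\bigl(w(F)+2\kappa(F)\bigr).
\]

\subsection{Elementary Operations}
\label{ssec:ops}

\paragraph{\op{Insert}.}
We are given a pipe between vertices $s$ and $s'$. Add a dipole of the same degree, and replace the pipe by two pipes, one from $s$ to the node of the dipole and one from its apex to $s'$. Choose the bijections so that they compose to the old one. The planar rotation systems of a dipole are those in which its two vertices have opposite rotations, so the new system is equivalent to the old one.

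\paragraph{\op{Decompose}$(J)$.}
We are given a union $J$ of components of the system. If $J$ is not planar, reject. Otherwise replace $J$ by one cone $C_v$ for each large vertex $v$ of $J$. The apex of $C_v$ is $v$, which keeps (copies of) its edges and its pipe. The forest $C_v-v$ has one tree for each block $B$ at $v$. If $\deg_B(v)\le2$, the tree is a single node incident to the edges of $B$ at $v$. Otherwise, take $T_{v,B}$, suppress its nodes of degree 2, and identify its leaves with $v$. Each remaining node comes from a P- or R-skeleton, and is treated as follows.
\begin{itemize}
\item A P-skeleton with at least four edges is called a \textbf{bond}. Both of its poles are large, so it yields a large node in two cones. Match these two nodes by a new pipe. The weight of the bond is the weight of this pipe.
\item Any other P- or R-skeleton has exactly two embeddings, which we encode by a new variable. Replace each node of degree $k$ that comes from this skeleton by a tree of $k-2$ nodes of degree 3. Add equations that tie these nodes to the variable, so that together they realize the reverse of the rotation of $v$ in the skeleton.
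\end{itemize}
Finally, suppose that $v$ has degree 3 in $J$ and that its three edges lie in one block. Then $v$ has degree 3 in exactly one skeleton, and we tie the variable of $v$ to the variable of that skeleton. The small vertices of $J$ are now discarded, but their variables are kept.

\begin{lemma}\label{lem:decompose}
\op{Decompose}$(J)$ takes time linear in the size of $J$. It either rejects correctly or produces an equivalent system.
\end{lemma}
\begin{proof}
By \ref{F1} and \ref{F2}, a rotation system of $J$ is planar if and only if the skeletons have embeddings for which two conditions hold at every vertex $v$. First, the rotation of $v$ restricted to each block $B$ with $\deg_B(v)\ge3$ is the leaf order of $T_{v,B}$. Second, no two blocks alternate at $v$. For small $v$, these conditions are either void or expressed by the last equation of the construction.

Let $v$ be large. The blocks of $C_v$ are its trees, each taken together with the apex. Such a block has a planar rotation system exactly when the rotation at the apex is the reverse of the leaf order of the tree. Hence, if the nodes receive the reversed rotations of $v$ in the skeletons, the two conditions at $v$ say precisely that the rotation system of $C_v$ is planar. The new pipes and equations say precisely that the rotations of the nodes arise in this way from embeddings of the skeletons. The running time follows from~\ref{F2}.
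\end{proof}

In the next operation, each cone involved is labeled \textbf{left} or \textbf{right}.

\paragraph{\op{Move}$(F,F')$.}
We are given a left cone $F$ and a right cone $F'$ whose apices are matched. Join them into a graph $J$ and apply \op{Decompose}$(J)$. The large nodes of $F$ become apices of right cones, and the large nodes of $F'$ become apices of left cones. A bond of $J$ is \textbf{one-sided} if both poles are nodes of $F$, or both are nodes of $F'$. Apply \op{Insert} twice to the pipe of each one-sided bond, so as to create two dipoles whose apices are matched with each other. These dipoles are left if the poles belong to $F$, and right otherwise.

\medskip
We say that the move \textbf{consumes} $F$ and $F'$. Thanks to the dipoles, every new pipe between two nodes connects a left cone with a right cone.

\begin{lemma}\label{lem:move}
\op{Move}$(F,F')$ either rejects correctly or produces an equivalent system.
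\end{lemma}
\begin{proof}
It suffices to show that every planar rotation system of $J$ extends to planar rotation systems of $F$ and $F'$ that satisfy the pipe between the apices. Embed a component of $J$ in the sphere and contract each tree of the two forests. The result is bipartite, so \ref{F3} provides a curve that crosses every fused edge once and separates the trees of $F$ from those of $F'$. Undo the contractions, and collapse either side of the curve to a point. This embeds the corresponding parts of $F$ and $F'$ with opposite rotations at the apices. If $J$ has several components, concatenate their rotations at the apex of $F$, and give the other apex the reverse order.
\end{proof}

The next lemma shows that $\kappa$ pays for the one-sided bonds.

\begin{lemma}\label{lem:kappa}
Let $u$ be the total weight of the one-sided bonds in \op{Move}$(F,F')$. Then the new cones $C$ satisfy
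\[
\sum_C\kappa(C)+u\le\kappa(F)+\kappa(F').
\]
Consequently, the move decreases $\Phi$ by at least $\ell(F)+\ell(F')$.
\end{lemma}
\begin{proof}
Let $u_L$ be the total weight of the bonds with both poles in $F$. By symmetry, it suffices to show that
\begin{equation}\label{eq:kappa}
\sum_{y\text{ large node of }F}\kappa(C_y)+u_L\le\kappa(F').
\end{equation}
In $J$, contract each tree of $F'$ to a single \emph{right vertex}. For nodes $y,y'$ of $F$, this changes neither the partition of the edges at $y$ into blocks nor the number of bridges between $y$ and $y'$, because these are determined by the components of $J-y$ and $J-\{y,y'\}$. So we may argue in the contracted graph.

Call a block \emph{cyclic} if it has at least two edges. If there is none, the left side of~\eqref{eq:kappa} is zero. Otherwise, let $b(y)$ be the number of cyclic blocks at $y$, so that $\kappa(C_y)=\max\{0,b(y)-1\}$. Let $r(B)$ be the number of right vertices in a cyclic block $B$. We have $r(B)\ge1$, since the nodes of $F$ induce a forest. At most $\kappa(F')+1$ right vertices lie in cyclic blocks, since each of them has degree at least 2. The incidences between the cyclic blocks and their vertices form a forest, and counting its edges gives
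\[
\sum_B\bigl(r(B)-1\bigr)+\sum_{y:\,b(y)\ge1}\bigl(b(y)-1\bigr)\le\kappa(F').
\]

It remains to show that the bonds of $B$ with both poles in $F$ have total weight at most $r(B)-1$. For each right vertex of $B$, mark one skeleton that contains it. The smallest subtree of the SPQR-tree that contains all marks has at most $r(B)$ leaves. Consider a bond with $k\ge4$ edges and with poles $y,y'$ in $F$. Each of its $k$ bridges contains a path from $y$ to $y'$, and the forest of $F$ contains at most one such path. Thus at least $k-1$ bridges contain a right vertex, and the bond has degree at least $k-1$ in the subtree. In any tree, the sum of $\deg-2$ over the vertices of degree at least 3 is at most the number of leaves minus 2, provided that such a vertex exists. The weights $k-3$ therefore sum to at most $r(B)-1$, which proves~\eqref{eq:kappa}.

The new cones have total weight $w(F)+w(F')-\ell(F)-\ell(F')+2u$. This gives the claim about $\Phi$.
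\end{proof}

\subsection{Preprocessing and Data Structures}
\label{ssec:ds}

A \textbf{hierarchy} $S$ is a rooted tree of cones in which the apex of each child is matched with a node of its parent. The root cone has \textbf{level} 0, and the \textbf{height} of $S$ is the number of levels. The apex and the weight $w(S)$ of $S$ are those of its root cone. The large nodes that do not lead to a child are the \textbf{terminals} of $S$. We extend $\ell$ and $\kappa$ to hierarchies by summation. Then
\begin{equation}\label{eq:tele}
w(S)=\ell(S)+\sum_{t\text{ terminal of }S}w(t)
\qquad\text{and}\qquad \kappa(S)\le4\ell(S)\le4w(S).
\end{equation}
By Lemma~\ref{lem:loss}, $\ell(S)=0$ if and only if $S$ is a path of dipoles.

\begin{definition}
A system is \textbf{layered} if its components are cones and are partitioned into hierarchies whose apices are matched among themselves. A \textbf{peak} is a pair of hierarchies with matched apices. Its weight is their common weight, and its loss is the sum of their losses. A pipe between two terminals is a \textbf{valley}. A valley with both ends in the same peak is a \textbf{loop} of that peak.
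\end{definition}

\begin{lemma}\label{lem:pre}
Given an instance of \textsc{synchronized planarity} of size $n$, we can in $O(n)$ time either reject it correctly or compute an equivalent layered system of size $O(n)$ in which every hierarchy is a single cone.
\end{lemma}
\begin{proof}
Drop all constraints on vertices of degree at most 2, and replace each pipe of degree 3 by an equation. Introduce a variable for each group. Replace each vertex of degree $k\ge3$ in the group by a tree of $k-2$ vertices of degree 3, and tie them to the variable so that they realize the reference rotation or its reverse. Next, take two disjoint copies of the instance, and match each unmatched large vertex with its own copy. The mirror image of a solution is again a solution, so using a solution in one copy and its mirror image in the other satisfies the new pipes. We thus have an equivalent system. Apply \op{Decompose} to the whole graph. The old pipes yield the peaks, and the bonds yield the valleys.
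\end{proof}

\paragraph{Data Structures.}
Let $S^\flat$ be the graph obtained from a hierarchy $S$ by joining every child to its parent. Its vertices are the apex, the terminals, and the small nodes of $S$. Deleting the apex from $S^\flat$ leaves a forest. The \textbf{cluster tree} of $S$ is the tree of cones, where each terminal and each small node is added as a leaf below its cone. We label the vertices of this tree by their levels and suppress the dipoles, which are exactly the vertices with one child.

We store $S^\flat$ and the cluster tree, and nothing else. They determine $S$: to recover a cone, contract the leaves below each of its children into one node, and contract all other vertices into the apex. The pipes at the apex and at the terminals are stored as pointers between the ends of edges.

\begin{lemma}\label{lem:ds}
The graph $S^\flat$ has at most $1+4\ell(S)$ vertices besides the apex, and the representation of $S$ has size $O(w(S))$. We can cut $S$ above a given level, or above all levels divisible by a given number, in time linear in $w(S)$ plus the total weight of the pipes that are cut. Conversely, we can attach hierarchies to terminals of other hierarchies in time linear in their total weight.
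\end{lemma}
\begin{proof}
A tree has $1+\sum(\text{number of children}-1)$ leaves, where the sum is over its inner vertices. Lemma~\ref{lem:loss} now gives the first claim. The second follows because $S^\flat$ is a forest plus the edges at the apex. To cut, traverse the cluster tree once to build the tree of pieces and to assign each leaf to its piece. Then route each edge of $S^\flat$ through the tree of pieces by climbing from both ends. This takes one step for each cut pipe that the edge crosses. To attach, fuse the matched edges, link the cluster trees, and update the levels in one traversal.
\end{proof}

\subsection{Collisions}
\label{ssec:collide}

We now define the sequence of moves that eliminates a peak. Its efficient implementation is postponed to Section~\ref{ssec:time}. A hierarchy is left (right) if all of its cones are left (right).

\begin{enumerate}[(1)]
\item[] \op{Collide}$(S,T,p,q)$. Input: a left hierarchy $S$ of height at most $p$ and a right hierarchy $T$ of height at most $q$ with matched apices, where $p$ and $q$ are powers of 2. Output: a set of hierarchies.
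\item If $p=q=1$, apply \op{Move}$(S,T)$ and return the new cones.
\item Otherwise assume that $p\ge q$; if $p<q$, exchange the roles of left and right. Cut $S$ above level $p/2$ into a top part $S_0$ and hierarchies $S_y$, where $S_y$ hangs from the terminal $y$ of $S_0$.
\item Call \op{Collide}$(S_0,T,p/2,q)$. This turns each $y$ into the apex of a right hierarchy $T_y$.
\item For each $y$, call \op{Collide}$(S_y,T_y,p/2,q)$. This turns each terminal $s$ of $T_y$ into the apex of a left hierarchy. Attach that hierarchy to the vertex matched with $s$, which is a terminal of a left output of Step~(3).
\item Return all hierarchies that remain.
\end{enumerate}

The procedure never inspects the pipes at the terminals of $S$ and $T$. To \textbf{collide} a peak whose hierarchies have height at most $K$, a power of 2, we label one hierarchy left and the other right, and call \op{Collide} with $p=q=K$.

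\begin{lemma}\label{lem:collide}
Unless it rejects, \op{Collide}$(S,T,p,q)$ consumes all cones of $S$ and $T$, and its output has the following properties.
\begin{enumerate}[label=(\alph*)]
\item\label{c:a} Each terminal $t$ of $S$ (of $T$) is the apex of a right (left) output $H_t$. The other outputs form peaks, one for each one-sided bond encountered.
\item\label{c:b} Left outputs have height at most $p$, and right outputs have height at most $q$.
\item\label{c:c} Every terminal of an output is matched with a terminal of an output of the opposite side. Any two outputs are connected by at most one such pipe.
\item\label{c:d} The one-sided bonds have total weight at most $8w(S)$, and the outputs have total weight at most $18w(S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove \ref{c:a}--\ref{c:c} by induction. For a single move they follow from the construction, because distinct bonds have distinct pairs of poles. In the recursive case, \ref{c:a}, \ref{c:b}, and the first part of~\ref{c:c} are inherited directly from the recursive calls.

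For the second part of~\ref{c:c}, let $P$ be a left output of Step~(3). By induction, at most one pipe connects $P$ with $T_y$. Hence the call for $y$ contributes at most one hierarchy $P_y$ that gets attached to $P$. Let $P^+$ consist of $P$ and all $P_y$, and let $Q$ be a final right output. If $Q$ comes from Step~(3), then it can be connected with $P^+$ only through $P$. If $Q$ comes from the call for $y$, then it can be connected with $P^+$ only through $P_y$. In both cases there is at most one pipe, by induction. Every other final left output comes from a single call in Step~(4), and induction applies to it directly.

By Lemma~\ref{lem:kappa}, the one-sided bonds have total weight at most $\kappa(S)+\kappa(T)$. Now \ref{c:d} follows from~\ref{c:a} and~\eqref{eq:tele}.
\end{proof}

\subsection{Toroidal Peaks}
\label{ssec:toroidal}

A peak is \textbf{toroidal} if it has a loop that connects its two hierarchies and has the same weight as the peak. By~\eqref{eq:tele}, both hierarchies are then paths of dipoles. They form a closed chain that is independent of the rest of the system. Following edges and pipes once around the chain defines a permutation $\pi$ of the edges at one of its vertices. The next lemma is the toroidal case of~\cite{FT22}.

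\begin{lemma}\label{lem:toroidal}
A toroidal peak has a solution if and only if all cycles of $\pi$ have the same length. This can be tested in time linear in its weight.
\end{lemma}
\begin{proof}
Each dipole and each pipe reverses the rotation, and the chain has equally many of both. So the solutions correspond to the cyclic orders preserved by $\pi$. Such an order exists if and only if $\pi$ is a power of a cyclic permutation of all the edges, that is, if and only if its cycles have equal length.
\end{proof}

\subsection{Main Algorithm}
\label{ssec:main}

For a layered system, let $W$ be the total weight of the peaks, and let
\[
\Psi=W+\sum_F\kappa(F),
\]
where the sum is over all cones. By Lemma~\ref{lem:ds}, the graph part of the system is stored in $O(W)$ space. By~\eqref{eq:tele}, we have $W\le\Psi\le9W$. Two subroutines decrease $\Psi$.

\paragraph{Subroutine \op{Open}$(\mathcal X)$.}
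We are given a set $\mathcal X$ of peaks. Collide each of them. Every valley with both ends in $\mathcal X$ now yields a peak. Every valley with exactly one end in $\mathcal X$ now matches the apex of an output with a terminal outside $\mathcal X$; attach the output to that terminal.

\begin{lemma}\label{lem:open}
Let $c(\mathcal X)$ be the total weight of the valleys with exactly one end in $\mathcal X$, and let $\ell(\mathcal X)$ be the total loss of $\mathcal X$. Then \op{Open}$(\mathcal X)$ produces a layered system and decreases $\Psi$ by at least $(c(\mathcal X)+\ell(\mathcal X))/2$.
\end{lemma}
\begin{proof}
The result is layered by Lemma~\ref{lem:collide}. Let $e$ be the total weight of the valleys with both ends in $\mathcal X$. By~\eqref{eq:tele}, the peaks in $\mathcal X$ have total weight $e+(c(\mathcal X)+\ell(\mathcal X))/2$. They are replaced by peaks of total weight $e+u$, where $u$ is the total weight of the one-sided bonds. By Lemma~\ref{lem:kappa}, the sum of the values $\kappa$ drops by at least $u$.
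\end{proof}

Call a peak \textbf{simple} if it has at most one loop and this loop, if present, connects its two hierarchies. By Lemma~\ref{lem:collide}\ref{c:c}, a peak is simple whenever both of its hierarchies are outputs of collisions with nothing attached. In particular, all peaks are simple after \op{Open} has been applied to the set of all peaks.

\paragraph{Subroutine \op{Peel}.}
We are given a layered system in which all peaks are simple. For each peak $X$ of this system in turn, do the following.
\begin{enumerate}[(i)]
\item While $X$ has a loop of smaller weight than $X$, collide $X$. The loop now yields a simple peak, which becomes the new $X$.
\item If $X$ has no loop, collide it. Otherwise $X$ is toroidal; apply Lemma~\ref{lem:toroidal}, and either reject or delete $X$.
\end{enumerate}
Only after all peaks have been processed, attach every hierarchy whose apex is matched with a terminal to that terminal.

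\begin{lemma}\label{lem:peel}
Unless it rejects, \op{Peel} produces a layered system and decreases $\Psi$ by at least the total weight $\omega$ of the loops in its input.
\end{lemma}
\begin{proof}
Every hierarchy of the input is consumed or deleted. Consider a valley created by a collision during \op{Peel}. Of the outputs of that collision, only the two that form the next peak $X$ can be collided later. So if both ends of the valley become apices, then it was the loop of $X$, and the peak that it yields is in turn consumed or deleted. If only one end becomes an apex, then the hierarchy with this apex is attached to an output of an earlier collision. Hence the attachments create no cycle, and the result is layered.

It also follows that every final peak comes from a one-sided bond or from a valley of the input that is not a loop. The former are paid for by Lemma~\ref{lem:kappa}. By~\eqref{eq:tele}, all valleys of the input weigh at most $W$ together, so the latter weigh at most $W-\omega$.
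\end{proof}

\paragraph{Algorithm.}
Apply Lemma~\ref{lem:pre}. Let $\Psi_0$ be the initial value of $\Psi$, and put $m=5\Psi_0$. Note that $m=O(n)$.
\begin{enumerate}[(I)]
\item While there is a peak, perform the following \textbf{round}.
\begin{enumerate}[label=(\alph*),ref=(I.\alph*)]
\item\label{s:cut} Let $K$ be the smallest power of 2 with $K\ge100m/W$. Cut every hierarchy above the levels $K,2K,\dots$. Apply \op{Insert} to each pipe that is cut, so that the new dipole forms a peak with the hierarchy below it.
\item\label{s:all} Apply \op{Open} to the set of all peaks.
\item\label{s:gain} If the loops weigh at least half of the current $W$, apply \op{Peel}. Otherwise, split the peaks into two classes so that the valleys between the classes have at least half the weight of all valleys that are not loops. Apply \op{Open} to a class whose total loss is at least that of the other.
\end{enumerate}
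\item Accept if the equations have a solution, and reject otherwise.
\end{enumerate}

The split in Step~\ref{s:gain} is found greedily in linear time: take the peaks one by one, and put each in the class to which its valleys have the smaller total weight. By Lemma~\ref{lem:collide}\ref{c:b}, every hierarchy that is collided during a round has height at most $K$.

For any part of the execution, we denote by $\Lambda$ the sum of $\ell(F)+\ell(F')$ over all moves in that part.

\begin{lemma}\label{lem:rounds}
Each round multiplies $\Psi$ by at most $\theta=7171/7200$. Over the whole execution, $\Lambda\le m$. The algorithm terminates and gives the correct answer.
\end{lemma}
\begin{proof}
Initially $\Phi=2\Psi_0$. By Lemma~\ref{lem:kappa}, only Step~\ref{s:cut} can increase $\Phi+\Lambda$, where $\Lambda$ refers to the moves made so far. We prove by induction that $\Phi+\Lambda\le m$ at all times, and that $\Psi\le\theta^t\Psi_0$ after $t$ rounds.

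Within a hierarchy, the total weight of the cones on a level does not increase with the level. So the pipes cut in Step~\ref{s:cut} weigh at most $\Phi/K\le m/K\le W/100$ together. The step increases $\Psi$ and $\Phi$ by this amount. By the induction hypothesis, the increases up to and including the current round sum to at most $\Psi_0/(100(1-\theta))<3\Psi_0$. Hence $\Phi+\Lambda\le m$ persists.

Step~\ref{s:all} does not increase $\Psi$. In Step~\ref{s:gain}, \op{Peel} decreases $\Psi$ by at least $W/2$. Suppose instead that the loops weigh $\omega<W/2$. Let $c$ be the weight of the other valleys, and let $L$ be the total loss of all peaks. Then $c+L/2=W-\omega>W/2$ by~\eqref{eq:tele}. By Lemma~\ref{lem:open}, $\Psi$ drops by at least $(c+L)/4\ge W/8$. In both cases the drop is at least $\Psi/72$, and $\frac{101}{100}\cdot\frac{71}{72}=\theta$.

As $\Psi$ is a nonnegative integer, the loop terminates. At that point only equations remain. By Lemmas~\ref{lem:move}, \ref{lem:pre}, and~\ref{lem:toroidal}, every step either rejects correctly or preserves equivalence.
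\end{proof}

\subsection{Running Time Analysis}
\label{ssec:time}

Until the proof of Theorem~\ref{thm:main}, we assume that the instance is positive. This assumption is used only to bound the running time. For the input $(S,T)$ of a call to \op{Collide}, let $J^\flat$ be the join of $S^\flat$ and $T^\flat$ at their apices. It arises from a positive system by repeatedly joining distinct components, so it is planar. Parallel edges of $J^\flat$ have one end in $S$ and one in $T$.

\paragraph{Thinning.}
We first show that four edges from each parallel class suffice to run a collision. An edge of $J^\flat$ between a terminal $a$ of $S$ and a terminal $b$ of $T$ consists of one edge from every cone on the paths from the two roots to $a$ and $b$.

\begin{lemma}\label{lem:thin}
Suppose that $J^\flat$ has four edges between a terminal $a$ of $S$ and a terminal $b$ of $T$, and consider a run of \op{Collide} on $(S,T)$. Then there are matched terminals $a'$ of $H_a$ and $b'$ of $H_b$ such that each of the four edges reappears as an edge $aa'$ of $H_a^\flat$ and an edge $bb'$ of $H_b^\flat$, and the pipe between $a'$ and $b'$ pairs these two edges.

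If a further edge $ab$ is added to the input, then the same moves form a run on the new input. The loss of every cone stays the same, and the output changes only by one more pair of edges $aa'$ and $bb'$.
\end{lemma}
\begin{proof}
Give the four edges distinct colors, and color their constituents in the cones accordingly. We maintain two properties. First, each cone either is uncolored or has four colored edges, all between its apex and a single large node. Second, all pipes preserve colors, except possibly those at the terminals of $S$ and $T$.

By the second property, a move involves either two uncolored cones or two colored ones. In the latter case, $J$ has four parallel colored edges between a node $y$ of $F$ and a node $z$ of $F'$. They are edges of the skeleton of a bond with poles $y$ and $z$. Hence their copies in $C_y$ and $C_z$ lead from the apex to the node of this bond, and the pipe of the bond pairs them. All other new cones are uncolored. So both properties persist. At the end, $a$ and $b$ are the only apices of outputs that have colored edges, and the first claim follows.

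A further parallel edge adds one edge to the skeleton of each of these bonds. It does not affect planarity, the other skeletons, or the rest of the block structure. In each colored cone it raises the weights of the apex and of one large node by 1, which leaves the loss unchanged.
\end{proof}

We implement every call to \op{Collide}, including the recursive ones, as follows.
\begin{itemize}
\item If $\ell(S)+\ell(T)=0$, return at once. Both inputs are paths of dipoles, and a move on two dipoles produces two dipoles. So the output consists of two paths of dipoles with matched terminals, where the terminal of $S$ receives a path as long as $T$, and vice versa.
\item Otherwise, set aside all but four edges of every parallel class of $J^\flat$ that has more than four. Run Steps~(1)--(5) on this \textbf{thinned} input. Then put the edges back into the output as described in Lemma~\ref{lem:thin}.
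\end{itemize}
By Lemma~\ref{lem:thin}, this produces the output of a run without thinning. Moreover, the input of each call has the same loss as in that run.

\paragraph{The grid of moves.}
The next lemma bounds these losses. It refers to the run without thinning. All calls at the same depth of the recursion have the same parameters $(p,q)$.

\begin{lemma}\label{lem:grid}
Consider the collision of a peak of weight $x$, and fix a depth of the recursion with parameters $(p,q)$. The inputs of all calls at this depth have total loss at most $\Lambda/\min\{p,q\}+O(x)$.
\end{lemma}
\begin{proof}
Let $(S,T)$ be the peak. We give each cone a \emph{position} $(i,j)$, and call $i$ its \emph{row} and $j$ its \emph{column}. The cones on level $h$ of $S$ have position $(h,0)$, and those on level $h$ of $T$ have position $(0,h)$. When a move consumes two cones at $(i,j)$, the new left cones get position $(i,j+1)$ and the new right cones get position $(i+1,j)$.

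To see that this is well defined, assign points to the large vertices. For a cone at $(i,j)$, the apex has the point $(i,j)$. The large nodes have the point $(i+1,j)$ if the cone is left, and $(i,j+1)$ if it is right. A node keeps its point when a move turns it into an apex, and all large nodes created by a move at $(i,j)$ have the point $(i+1,j+1)$. By induction, every pipe, except possibly those at the terminals of $S$ and $T$, matches two vertices with the same point. Hence the two cones of a move have the same position. It also follows that all cones of a left hierarchy lie in one column, with the row increasing by one per level. The symmetric statement holds for right hierarchies.

If the apices of the input of a call have the point $(i_0,j_0)$, then those of its subcalls have the point $(i_0,j_0)$ or $(i_0+p/2,j_0)$, or symmetrically $(i_0,j_0+q/2)$. Therefore, in a call with parameters $(p,q)$, the left input lies in a column divisible by $q$, and the right input lies in a row divisible by $p$.

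Let $A_j$ be the total loss of the left cones in column $j$ that are consumed at some time. Calls at the same depth have disjoint inputs, and they consume them. So the left inputs at our depth have total loss at most $\sum_{q\mid j}A_j$. We show that the sequence $(A_j)$ can decrease by only $O(x)$ in total.

Consider one move on $F$ and $F'$, and let $x'=w(F)=w(F')$. Let $u_L$ and $u_R$ be the total weights of the bonds with both poles in $F$ and in $F'$, respectively, and let $\beta$ be the total weight of the other bonds. Let $L$ and $R$ be the total losses of the new left and right cones. The inserted dipoles have loss zero. The other new left cones have total weight $x'-\ell(F')$, and their large nodes have total weight $\beta+2u_R$. Thus
\[
L=x'-\ell(F')-\beta-2u_R\qquad\text{and, symmetrically,}\qquad R=x'-\ell(F)-\beta-2u_L .
\]
Subtracting gives the conservation law
\begin{equation}\label{eq:conserve}
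\ell(F)-L=\ell(F')-R+2u_R-2u_L .
\end{equation}

Sum~\eqref{eq:conserve} over all moves in column $j$. These moves create all left cones of column $j+1$. So the left side becomes $A_j-A_{j+1}-E_{j+1}$, where $E_{j+1}$ is the total loss of the left cones in column $j+1$ that are never consumed. On the right side, each cone $F'$ either belongs to level $j$ of $T$ or was created by a move in the same column $j$. Hence the terms $\ell(F')-R$ sum to at most the total loss $t_j$ of level $j$ of $T$. Writing $u_j$ for the total weight of the one-sided bonds in column $j$, we obtain
\[
A_j-A_{j+1}\le D_j:=E_{j+1}+t_j+2u_j .
\]
The numbers $D_j$ are nonnegative. The cones that are never consumed belong to the output, so~\eqref{eq:tele} and Lemma~\ref{lem:collide}\ref{c:d} give $\sum_jD_j\le18x+x+16x$.

For $j\le j'<j+q$ we have $A_j\le A_{j'}+D_j+\dots+D_{j+q-1}$. Averaging over $j'$ and summing over the multiples $j$ of $q$ yields
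\[
\sum_{q\mid j}A_j\le\frac1q\sum_jA_j+35x .
\]
The same argument, with rows in place of columns and $p$ in place of $q$, applies to the right inputs. The consumed left and right cones have total loss $\Lambda$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:colltime}
A peak of weight $x$ whose hierarchies have height at most $K$ can be collided in time $O(\Lambda+x\log 2K)$.
\end{lemma}
\begin{proof}
Every call spends time linear in the weight of the input that it receives, either to return at once or to thin the input and restore the output. For the initial call this is $O(x)$. For every other call we charge it to the caller.

Consider a call whose input has loss $\lambda\ge1$. By Lemma~\ref{lem:ds}, the planar graph $J^\flat$ has at most $2+4\lambda$ vertices. After thinning, its edges have multiplicity at most 4, so the thinned input has weight $O(\lambda)$. By~\eqref{eq:tele} and Lemma~\ref{lem:collide}\ref{c:d}, the inputs and outputs of all direct subcalls have total weight $O(\lambda)$. By Lemmas~\ref{lem:decompose} and~\ref{lem:ds}, the move in Step~(1), or the cutting and attaching in Steps~(2)--(4), takes $O(\lambda)$ time. So the call is charged $O(\lambda)$ in total.

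The recursion has $O(\log 2K)$ depths, and $\min\{p,q\}$ equals each power of 2 at no more than two of them. Summing the bound of Lemma~\ref{lem:grid} over all depths completes the proof.
\end{proof}

\paragraph{Peeling.}
A peak and its loop may have almost the same weight. In that case \op{Peel} performs many collisions on heavy peaks, and we cannot afford to read each of these peaks in full.

\begin{lemma}\label{lem:peeltime}
If all hierarchies have height at most $K$, then \op{Peel} can be implemented in time $O(\Lambda+W\log 2K)$.
\end{lemma}
\begin{proof}
Consider one iteration of the while loop. Let $a$ and $b$ be the ends of the loop of $X$, and let $\delta=w(X)-w(a)\ge1$ be the amount by which the weight of $X$ is about to drop. By~\eqref{eq:tele}, the loss of $X$ and the weights of its terminals other than $a$ and $b$ sum to $2\delta$. By Lemma~\ref{lem:ds}, $J^\flat$ therefore has $O(\delta)$ vertices, and only $O(\delta)$ of its edges are not of the form $ab$.

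We store these edges and four of the edges $ab$ explicitly (all of them, if there are fewer than four). The other edges $ab$ are \emph{dormant} and are kept in a separate pool, whose size we record. By Lemmas~\ref{lem:thin} and~\ref{lem:colltime}, it suffices to collide the explicit part, which takes $O(\Lambda+\delta\log2K)$ time and produces outputs of total size $O(\delta)$. It remains to set up the same representation for the next peak $(H_a,H_b)$ in $O(\delta)$ time. This is immediate if the pool is empty, so assume that it is not.

A dormant edge is stored as two records, one for each end. A record has two pointers. The \emph{edge pointer} leads to the other end of its edge, and the \emph{loop pointer} leads to the end with which the loop pairs it. By Lemma~\ref{lem:thin}, after the collision a record at $a$ stands for an edge $aa'$ of $H_a^\flat$, and a record at $b$ stands for an edge $bb'$ of $H_b^\flat$. We regard these records as the ends at $a'$ and $b'$. The pipe between $a'$ and $b'$ is the loop of the next peak, and it pairs the two records of each old dormant edge. The next graph $J^\flat$ arises by joining $H_a^\flat$ and $H_b^\flat$ along the old loop. So two records that were paired by the old loop now form an edge $a'b'$.

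In other words, the two pointers of a record simply exchange their meanings, and we note this by flipping one flag for the whole pool. The only exceptions are the records that the old loop paired with an end of an explicit edge. There are $O(\delta)$ of them. We find them from the explicit side and make their new edges explicit. Finally, we transfer edges $a'b'$ between the explicit part and the pool until four of them, or all of them, are explicit. This affects $O(\delta)$ edges.

For each peak of the input, the values $\delta$ and the weight of the last peak $X$ sum to the weight of the original peak. The initial setup and Step~(ii) read the current peak in full, but each happens only once per peak of the input. All outputs together have size $O(W)$, so the final attachments take $O(W)$ time by Lemma~\ref{lem:ds}.
\end{proof}

\begin{theorem}\label{thm:main}
\textsc{Atomic embeddability} and \textsc{synchronized planarity} can be decided deterministically in $O(n)$ time, where $n$ is the size of the instance.
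\end{theorem}
\begin{proof}
By Observation~\ref{obs:local}, it suffices to treat \textsc{synchronized planarity}. The algorithm is correct by Lemma~\ref{lem:rounds}, and its preprocessing takes $O(n)$ time.

Suppose first that the instance is positive. Let $W_t$ be the value of $W$ after $t$ rounds. During the next round we have $W=O(W_t)$ and $K<200m/W_t$. By Lemmas~\ref{lem:ds}, \ref{lem:colltime}, and~\ref{lem:peeltime}, this round takes time $O(\Lambda+f(W_t))$, where $f(z)=z\log(400m/z)$ and $\Lambda$ refers to the moves of the round. By Lemma~\ref{lem:rounds}, the values $\Lambda$ sum to at most $m$, and $W_t\le\theta^t\Psi_0$. The function $f$ is increasing on $(0,m]$, so
\[
\sum_tf(W_t)\le\sum_{t\ge0}\theta^t\Psi_0\log\frac{2000}{\theta^t}=O(\Psi_0).
\]
Hence all rounds together take $O(n)$ time. In particular they generate $O(n)$ equations. Each equation has the form $\xi\oplus\eta=c$, so one graph search decides whether they have a solution.

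We have shown that there is an absolute constant $C$ such that the algorithm accepts every positive instance within $Cn$ steps. It never accepts a negative instance. We therefore stop it after $Cn$ steps and reject if it has not accepted by then.
\end{proof}

\section{Clustered Planarity, Thickenability, and Connected SEFE}
\label{sec:appl}

For a clustered graph, let $n$ be the total number of vertices, edges, and clusters. Let $d$ be the number of pairs $(e,C)$ such that the cluster $C$ contains exactly one endpoint of the edge $e$. The clustering is \textbf{flat} if the clusters are pairwise disjoint.

\begin{corollary}\label{cor:cplanar}
C-planarity can be tested in $O(n+d)$ time. In particular, it can be tested in $O(n^2)$ time in general, and in $O(n)$ time if the clustering is flat or has bounded depth.
\end{corollary}
\begin{proof}
The cluster boundaries divide the sphere into regions. Let $H$ be the tree of these regions, and subdivide each edge once in every region through which it has to pass. The surface $\mathcal H$ is a sphere whose circles are the cluster boundaries, so we obtain an equivalent instance of \textsc{atomic embeddability}; cf.~\cite{FT22,BFR23}. It has size $O(n+d)$ and can be built in this time. Apply Theorem~\ref{thm:main}, and note that $d=O(nh)$ if the clusters are nested to depth $h$.
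\end{proof}

The size of a 2-polyhedron is the size of its 1-skeleton plus the total length of the cycles that bound its facets.

\begin{corollary}\label{cor:thick}
Thickenability of a 2-polyhedron can be tested in linear time.
\end{corollary}
\begin{proof}
An edge $uv$ of the 1-skeleton appears as a vertex in the link of $u$ and as a vertex in the link of $v$. The edges at either vertex correspond to the facets that contain $uv$. By Neuwirth's theorem~\cite{Neu68}, as stated in~\cite{FT22}, the polyhedron is thickenable if and only if its links have spherical embeddings in which every such pair of vertices has opposite rotations. This is an instance of \textsc{synchronized planarity} of linear size.
\end{proof}

The problem \textsc{connected sefe-2} asks whether two graphs with a connected intersection have planar drawings that agree on the intersection. The problem \textsc{partially PQ-constrained planarity} asks for a planar embedding in which, at each vertex, the cyclic order of a given subset of the edges is allowed by a given PQ-tree. Bl\"asius, Fink, and Rutter~\cite{BFR23} reduced both problems to \textsc{synchronized planarity} in linear time, so Theorem~\ref{thm:main} applies to them as well.

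\begin{corollary}
\textsc{Connected sefe-2} and \textsc{partially PQ-constrained planarity} can be decided in linear time.
\end{corollary}

\paragraph{Open problems.}
For deeply nested clusters, $d$ can be quadratic in $n$, and Corollary~\ref{cor:cplanar} does not settle whether c-planarity can be tested in time near-linear in $n$ alone. Also, we have not shown how to output an embedding of a positive instance in linear time. The slower algorithm of~\cite{BFR23} does construct one.

\end{document}
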